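\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{maintheorem}{Main theorem}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introcorollary}[introtheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\iE}{\tilde{E}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}

\title[Strong property (T) in two-dimensional buildings]{Strong property (T) for all lattices on irreducible two-dimensional Euclidean buildings}
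\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every lattice on a thick, locally finite building of type $\tilde A_2$, $\tilde C_2$ or $\tilde G_2$ has Lafforgue's strong property (T) with respect to all superreflexive Banach spaces and all Banach spaces of type $2$. We also show that these lattices are always undistorted. This extends a theorem of Lécureux, de la Salle and Witzel on undistorted $\tilde A_2$-lattices, and it yields infinite, finitely presented simple groups with strong property (T).
\end{abstract}

\maketitle

\section*{Introduction}

Lafforgue's strong property (T) \cite{Laf08} asks that suitable averages over a group converge to a projection on the invariant vectors, in every representation of small exponential growth on a given Banach space (Definition~\ref{def:strongT}). For higher rank simple groups over non-Archimedean local fields, and for their lattices, it holds with respect to every space of nontrivial type \cite{Laf09,Liao,Sal}. Yao \cite{Yao} recently obtained the same for $\mathrm{SL}_3(\mathbb R)$. All these proofs rely on Fourier analysis.

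In dimension two there are exotic Euclidean buildings, whose lattices have no ambient algebraic group. Lécureux, de la Salle and Witzel \cite{LSW} proved strong property (T) for lattices on $\tilde A_2$-buildings under two hypotheses: the lattice is undistorted, and the Banach space is \emph{admissible}. They showed that spaces of type $p$ and cotype $r$ with $\frac1p-\frac1r<\frac14$ are admissible, as are the spaces derived from these by operations such as interpolation. They conjectured that nontrivial type suffices. In types $\tilde C_2$ and $\tilde G_2$, cocompact lattices are known to have property (T) \cite{Opp24} and the normal subgroup property \cite{LW}. We know of no result on strong property (T) for exotic lattices of these types, even for Hilbert spaces.

We treat all three types, remove the hypothesis on the lattice, and enlarge the supply of Banach spaces. Admissibility is defined for all types in Definition~\ref{def:admissible}. In type $\tilde A_2$ it is the notion of \cite{LSW}, by Proposition~\ref{prop:A2}.

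\begin{maintheorem}
Let $X$ be a thick, locally finite building of type $\tilde A_2$, $\tilde C_2$ or $\tilde G_2$, and let $\Gamma$ be any lattice on $X$. Then $\Gamma$ is finitely generated and has strong property (T) with respect to each space that is admissible for $X$. The following spaces are admissible:
\begin{enumerate}
\item all superreflexive spaces;
\item all spaces of type $2$, and all spaces of cotype $2$ and nontrivial type;
\item if $X$ has type $\tilde A_2$, all spaces of type $p$ and cotype $r$ with $\frac1p-\frac1r<\frac12$.
\end{enumerate}
\end{maintheorem}

The first consequence is the analogue for these lattices of the fixed point conjecture of Bader, Furman, Gelander and Monod \cite{BFGM}. For algebraic groups, its proof was completed in \cite{Opp22,LS}.

\begin{introcorollary}\label{cor:fixed}
Let $\Gamma$ be as above and let $E$ be admissible. Then $H^1(\Gamma,\pi)=0$ for every representation $\pi$ of subexponential growth on $E$. In particular, every affine isometric action of $\Gamma$ on a uniformly convex space has a fixed point.
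\end{introcorollary}

Some of the cocompact $\tilde C_2$-lattices of Titz Mite and Witzel \cite{TW} are simple, by a theorem of Lécureux and Witzel \cite{LW}. Hence:

\begin{introcorollary}
There are infinite, finitely presented simple groups that have strong property (T) with respect to every superreflexive space.
\end{introcorollary}

Whether every $\tilde A_2$-lattice is undistorted is left open in \cite[\S9]{LSW}. For arithmetic lattices this is the theorem of Lubotzky, Mozes and Raghunathan \cite{LMR}. We prove it in general.

\begin{introtheorem}\label{thm:undistorted}
Let $X$ and $\Gamma$ be as in the main theorem. Then $\Gamma$ is finitely generated, and its orbit maps to $X$ are quasi-isometric embeddings.
\end{introtheorem}

One would like the main theorem for all spaces of nontrivial type, and we do not achieve this. Our criteria do not apply to a non-superreflexive space whose type and cotype are far apart, so \cite[Conjecture~5.13]{LSW} remains open.

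As in \cite{Laf08,LSW}, the proof starts from a norm estimate on a finite piece of the building. We consider an operator that transports functions along a wall. It is a product of one factor per vertex, a form of the factorizations in \cite{Laf09} and \cite[Proposition~5.2]{LSW}. The factor at a special vertex turns out to be an average of pairwise independent centred vectors, so uniform convexity gives a fixed gain at each such vertex. Accumulating gains of this kind is an idea of Oppenheim \cite{Opp22}, used for Heisenberg groups there and in \cite{LS}. For spaces that are not superreflexive we measure the same factors in Gaussian norms.

We work with chambers rather than vertices. The limit of the averaging operators is then directly seen to be constant, and no separate study of harmonic functions is needed. Non-cocompact lattices are handled with a scale of weighted norms, a variant of the two-step representations of \cite{Sal}. For Theorem~\ref{thm:undistorted} we join two orbit points inside a random apartment, following the approach of Leuzinger and Young \cite{LY} to arithmetic groups. An induction on the distance takes the place of reduction theory.

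Section~\ref{sec:buildings} sets up random apartments and averaging operators. Section~\ref{sec:outline} reduces the main theorem to Theorem~\ref{thm:undistorted}, a convergence statement and a criterion for admissibility. After two Banach space lemmas in Section~\ref{sec:prelim}, the criterion is proved in Section~\ref{sec:norm}. Sections~\ref{sec:averaging} and~\ref{sec:convergence} prove convergence, and Section~\ref{sec:undistorted} proves Theorem~\ref{thm:undistorted}.

\section{Buildings of type $\tilde A_2$, $\tilde C_2$ and $\tilde G_2$}\label{sec:buildings}

Our reference for buildings is \cite{AB}.

\subsection{The model apartment}
Let $(W,S)$ be the Coxeter system of $X$, acting on the Euclidean plane $\Sigma$. Let $\Lambda\subset W$ be the lattice of translations, and let $\sigma_H$ be the reflection in a wall $H$. The walls have $m$ directions, where $m=3,4$ or $6$. These directions cut the space of vectors into $2m$ closed \emph{Weyl cones}. Each boundary ray of a Weyl cone contains a nonzero element of $\Lambda$. A vertex is \emph{special} if it lies on $m$ walls. Two walls at angle $\pi/m$ meet in a special vertex, so special vertices occur periodically along every wall.

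A chamber $d$ of $\Sigma$ is \emph{between} $c$ and $e$ if no wall separates $d$ from both $c$ and $e$. This is the case if there are interior points $\bar c,\bar d,\bar e$ of the three chambers such that $\bar d-\bar c$ and $\bar e-\bar d$ lie in a common Weyl cone.

\subsection{Random apartments}
We identify $X$ with its set of chambers. We write $\delta$ for the Weyl distance and $\ell$ for the gallery distance, both in $X$ and in $\Sigma$. Every panel of type $s$ lies in the same number $q_s+1\geq3$ of chambers, and $q_s$ depends only on the conjugacy class of $s$ \cite[\S2]{Par}. So each wall $H$ of $\Sigma$ has a parameter $q_H$, and $q_{wH}=q_H$ for $w\in W$.

Let $Y$ be a nonempty finite set of chambers of $\Sigma$, and let $\cW(Y)$ be the set of walls separating two of its chambers. An \emph{embedding} of $Y$ is a map $Y\to X$ preserving $\delta$. Every embedding extends to $\Sigma$ \cite[Theorem~5.73]{AB}. The extension is unique on the convex hull of $Y$, because a minimal gallery is determined by its type and its ends.

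\begin{lemma}\label{lem:count}
If $Y\subset Y'$ are finite, every embedding of $Y$ has exactly $\prod_{H\in\cW(Y')\setminus\cW(Y)}q_H$ extensions to $Y'$.
\end{lemma}

\begin{proof}
Passing to convex hulls changes neither the embeddings nor the sets $\cW$. By induction we may therefore assume that $Y$ is convex and $Y'=Y\cup\{c\}$, where $c\notin Y$ is $s$-adjacent to some $c'\in Y$ across a wall $H$. Then $Y$ lies on one side of $H$. So $\cW(Y')=\cW(Y)\sqcup\{H\}$, and $\delta(d,c)=\delta(d,c')s$ is longer than $\delta(d,c')$ for all $d\in Y$. By the axioms of a building, each of the $q_H$ chambers $s$-adjacent to the image of $c'$ is a possible image of $c$.
\end{proof}

Thus an embedding of $Y$ has a \emph{random extension} $\phi\colon\Sigma\to X$, whose restriction to each finite $Y'\supset Y$ is uniformly distributed. Conditioning on $\phi|_{Y'}$ gives the random extension of $\phi|_{Y'}$. These laws are instances of the prouniform measures of \cite{BFL,LW}. They have a Markov property.

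\begin{lemma}\label{lem:markov}
Let $\emptyset\neq Y_0\subset Y$ and let $e$ be a chamber. Assume that every wall separating $e$ from all of $Y_0$ separates $e$ from all of $Y$. Then the law of $\phi(e)$ given $\phi|_Y$ is its law given $\phi|_{Y_0}$.
\end{lemma}

\begin{proof}
Both laws are uniform, and the first support is contained in the second. The supports have equal size by Lemma~\ref{lem:count}.
\end{proof}

\subsection{Averaging operators}
For chambers $c,d$ of $\Sigma$ and a vector-valued function $f$ on $X$, let $A(c,d)f(x)$ be the average of $f$ on $\{y\mid\delta(x,y)=\delta(c,d)\}$. Then $A(wc,wd)=A(c,d)$ for $w\in W$, and Lemma~\ref{lem:markov} gives
\begin{equation}\label{eq:product}
A(c,d)A(d,e)=A(c,e)\quad\text{if $d$ is between $c$ and $e$.}
\end{equation}
When $\delta(c,d)=s\in S$ we write $A_s$. We have $q_sA_s^2=(q_s-1)A_s+1$. So the $A(c,d)$ span an algebra (the Iwahori--Hecke algebra) in which each $A_s$ is invertible.

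\begin{lemma}\label{lem:move}
For all chambers $c,c',d$ we have
\[
A(c',d)=U\,A(c,d)\quad\text{and}\quad A(d,c')=A(d,c)\,V,
\]
where $U$ and $V$ are products of $\ell(c,c')$ operators $A_s^{\pm1}$. They depend on $d$ only through its position relative to the walls separating $c$ from $c'$.
\end{lemma}

\begin{proof}
Following a minimal gallery, we may assume that $c$ and $c'$ are adjacent. Then $c$ is between $c'$ and $d$, or $c'$ is between $c$ and $d$, according to the side of their common wall on which $d$ lies. Apply \eqref{eq:product}.
\end{proof}

\section{Outline of proof}\label{sec:outline}

\subsection{Lattices and strong property (T)}
A \emph{lattice} on $X$ is a group $\Gamma$ acting by simplicial automorphisms, with finite chamber stabilizers $\Gamma_x$, such that $\sum_{x\in\Gamma\backslash X}1/|\Gamma_x|<\infty$. Summing over vertices, as in \cite{LSW}, gives the same notion.

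\begin{definition}\label{def:strongT}
A finitely generated group $\Gamma$, with word length $|\cdot|$, has \emph{strong property (T)} with respect to a Banach space $E$ if there are $\alpha>0$ and finitely supported probability measures $\mu_n$ on $\Gamma$ with the following property. Whenever $\pi$ is a representation on $E$ with $\sup_\gamma e^{-\alpha|\gamma|}\norm{\pi(\gamma)}<\infty$, the operators $\pi(\mu_n)$ converge in norm to a projection on the space $E^\Gamma$ of invariant vectors.
\end{definition}

This is \cite[Definition~2.1]{LSW}. It passes from a subgroup of finite index to the whole group: multiply $\mu_n$ on the left by the uniform measure on a set of coset representatives. The conclusion of Theorem~\ref{thm:undistorted} passes up as well. So from now on $\Gamma$ is a type-preserving lattice.

Let $\vol$ be the probability measure on $\Gamma\backslash X$ that gives $x$ a mass proportional to $1/|\Gamma_x|$. If $w\in W$ and $\Phi\geq0$ is a $\Gamma$-invariant function on $X\times X$, then
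\begin{equation}\label{eq:transport}
\int\mathop{\E}_{y:\,\delta(x,y)=w}\Phi(x,y)\,d\vol(x)=\int\mathop{\E}_{x:\,\delta(x,y)=w}\Phi(x,y)\,d\vol(y).
\end{equation}
Indeed, the two averages are over sets of equal size, so both sides are the same multiple of the sum of $\Phi(x,y)/|\Gamma_x\cap\Gamma_y|$ over the orbits of such pairs. In particular $A(c,d)$ preserves the integral of invariant functions.

\subsection{Strategy of the proof}
Fix $x_0\in X$ and put
\[
|\gamma|_X=\ell(x_0,\gamma x_0),\quad h(x)=\min_\gamma\ell(x,\gamma x_0),\quad\Gamma(x)=\{\gamma\mid\ell(x,\gamma x_0)=h(x)\}.
\]
The function $h$ is $\Gamma$-invariant and $1$-Lipschitz. The set $\Gamma(x)$ is finite, and $\Gamma(\gamma x)=\gamma\Gamma(x)$. Let $\pi$ be a representation on $E$ such that
\begin{equation}\label{eq:growth}
\norm{\pi(\gamma)}\leq Ce^{\alpha|\gamma|_X}
\end{equation}
for some $\alpha\geq0$. The value of $C$ may change from line to line.

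For $x\in X$ and $1\leq i\leq6$, define norms on $E$ by
\[
\norm{\xi}_x^2=\mathop{\E}_{\gamma\in\Gamma(x)}\norm{\pi(\gamma^{-1})\xi}^2,\qquad\norm{\xi}_{x,i}=e^{-2i\alpha h(x)}\norm{\xi}_x.
\]
They satisfy $\norm{\pi(\gamma)\xi}_{\gamma x,i}=\norm{\xi}_{x,i}$. If $\gamma\in\Gamma(x)$ and $\gamma'\in\Gamma(y)$, then $|\gamma^{-1}\gamma'|_X\leq2h(x)+2\ell(x,y)$. Hence, for $i\leq5$,
\begin{equation}\label{eq:compare}
\norm{\xi}_{x,i+1}\leq Ce^{12\alpha\ell(x,y)}\norm{\xi}_{y,i}.
\end{equation}
Let $\iE_i$ be the Banach space of maps $f\colon X\to E$ with $f(\gamma x)=\pi(\gamma)f(x)$ and
\[
\norm{f}_i^2=\int\norm{f(x)}_{x,i}^2\,d\vol(x)<\infty.
\]
Evaluation at any chamber is continuous on $\iE_i$. We write $\norm{\cdot}_{i\to j}$ for the norm of an operator $\iE_i\to\iE_j$. Jensen's inequality, \eqref{eq:compare} and \eqref{eq:transport} give
\begin{equation}\label{eq:trivial}
\norm{A(c,d)}_{i\to i+1}\leq Ce^{12\alpha\ell(c,d)}.
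\end{equation}

Choose nonzero $\omega_1,\omega_2\in\Lambda$ on the two boundary rays of a Weyl cone, and put $\kappa=\omega_1+\omega_2$. Fix a chamber $d_0$ of $\Sigma$ and let $P_n=A(d_0,d_0+n\kappa)$.

\begin{theorem}\label{thm:convergence}
Let $E$ be admissible. There is $\alpha_0>0$, depending only on $X$, $\omega_1$, $\omega_2$ and $E$, such that the following holds if $\pi$ satisfies \eqref{eq:growth} with $\alpha\leq\alpha_0$. The operators $P_n\colon\iE_1\to\iE_6$ converge in norm, exponentially fast, to an operator $P$ whose range consists of constant functions.
\end{theorem}

\begin{proof}[Proof of the main theorem]
The listed spaces are admissible by Theorem~\ref{thm:admissible}. By Theorem~\ref{thm:undistorted}, $\Gamma$ is finitely generated, and a representation of small enough exponential growth for the word length satisfies \eqref{eq:growth} with $\alpha=\alpha_0$.

For $\xi\in E$ let $f_\xi(y)$ be the average of $\pi(\gamma)\xi$ over $\gamma\in\Gamma(y)$. This map is equivariant and $\norm{f_\xi(y)}_y\leq Ce^{2\alpha h(y)}\norm{\xi}$, so $\norm{f_\xi}_1\leq C\norm{\xi}$. Choose $y$ uniformly with $\delta(x_0,y)=\delta(d_0,d_0+n\kappa)$, then $\gamma$ uniformly in $\Gamma(y)$, and let $\mu_n$ be the law of $\gamma$. It has finite support, and $\pi(\mu_n)\xi=P_nf_\xi(x_0)$. By Theorem~\ref{thm:convergence}, $\pi(\mu_n)$ converges in norm to $\xi\mapsto Pf_\xi(x_0)$. This operator takes values in $E^\Gamma$, since $Pf_\xi$ is constant and equivariant. It is the identity on $E^\Gamma$, as every $\pi(\mu_n)$ is.
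\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fixed}]
For a cocycle $b$, the formula $\gamma(\xi,t)=(\pi(\gamma)\xi+tb(\gamma),t)$ defines a representation of subexponential growth on the admissible space $E\oplus\C$ (or $E\oplus\mathbb R$ if $E$ is real). The $\mu_n$-averages of $(0,1)$ converge to an invariant vector $(\xi,1)$, so $b(\gamma)=\xi-\pi(\gamma)\xi$.
\end{proof}

\section{Functional analysis preliminaries}\label{sec:prelim}

We use three standard facts, see \cite{Pis,HNVW}. A superreflexive space has an equivalent uniformly convex norm. The dual of a space of nontrivial type has nontrivial type. The dual of a space of type $2$ has cotype $2$.

\subsection{Uniform convexity}

\begin{lemma}\label{lem:convex}
Let $E$ be uniformly convex. There is $\rho<1$ such that, for all $t\geq2$ and all pairwise independent centred $F_1,\dots,F_t\in L^2(E)$,
\[
\E\Big\lVert\frac1t\sum_aF_a\Big\rVert^2\leq\rho^2\,\frac1t\sum_a\E\norm{F_a}^2.
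\]
For scalar variables this holds with $\rho^2=1/t$.
\end{lemma}

\begin{proof}
The scalar case is orthogonality. In general $\frac1t\sum F_a$ is the average of $\frac12(F_a+F_{a'})$ over $a\neq a'$, so we may take $t=2$. There is $K$ such that for all $\xi,\eta\in E$, with $M=\frac12(\norm{\xi}^2+\norm{\eta}^2)$,
\[
\norm{\xi-\eta}^2\leq\tfrac12M+K\big(M-\norm{\tfrac12(\xi+\eta)}^2\big).
\]
To see this, normalize $M=1$. The left side is then at most $4$, and if it exceeds $\frac12$, uniform convexity bounds the bracket away from $0$. Apply the inequality to $F_1,F_2$ and take expectations. By independence and Jensen's inequality, $\E\norm{F_1-F_2}^2\geq\E M$. The lemma follows with $\rho^2=1-\frac1{2K}$.
\end{proof}

\subsection{Gaussian norms}
Let $\Omega$ be a finite set with the uniform probability, and let $(g_y)_{y\in\Omega}$ be independent standard real Gaussian variables. For a map $\zeta$ defined on $\Omega$ and for $f\colon\Omega\to E$, put
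\[
\norm{f}_\zeta^2=\frac1{|\Omega|}\sum_{z\in\zeta(\Omega)}\E\Big\lVert\sum_{\zeta(y)=z}g_yf(y)\Big\rVert^2.
\]
If $\zeta$ is injective, this is the norm of $L^2(\Omega;E)$.

\begin{lemma}\label{lem:gauss}
\begin{enumerate}
\item Let $E$ have type $p$ and cotype $r$, with constants at most $C_E$. If each fibre of $\zeta$ is a union of at most $N$ fibres of $\zeta'$, then
\[
\norm{f}_\zeta\leq C_EN^{\frac1p-\frac12}\norm{f}_{\zeta'}\quad\text{and}\quad\norm{f}_{\zeta'}\leq C_EN^{\frac12-\frac1r}\norm{f}_\zeta.
\]
\item Let $T\colon L^2(\Omega_1)\to L^2(\Omega_2)$ have a real matrix whose $(y_2,y_1)$-entry vanishes unless $\zeta_1(y_1)=\zeta_2(y_2)$. Then $\norm{Tf}_{\zeta_2}\leq\norm{T}\,\norm{f}_{\zeta_1}$, where $\norm{T}$ is the norm on scalar functions.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The Gaussian sum over a fibre of $\zeta$ is a sum of at most $N$ independent symmetric vectors, so we may insert random signs. Apply the type or cotype inequality, and then Hölder's inequality.

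(2) For a real matrix $B$ one has $\E\norm{\sum_ig_i\sum_jB_{ij}\xi_j}^2\leq\norm{B}^2\,\E\norm{\sum_jg_j\xi_j}^2$ \cite[\S6.1]{HNVW}. Apply this to each block of the matrix $(|\Omega_1|/|\Omega_2|)^{1/2}T$, whose norm on $\ell^2$ is $\norm{T}$.
\end{proof}

\section{Norm estimates}\label{sec:norm}

The group $\Gamma$ plays no role in this section.

\subsection{Transport along a wall}
Choose a wall $H$ of $\Sigma$, a side $H^+$ of it, and a direction along it. Let $H^-$ be the other side. Number the chambers of $H^+$ with an edge on $H$ consecutively as $c_k$, $k\in\Z$, in the chosen direction. Put $c_k^-=\sigma_Hc_k$, and let $v_k\in H$ be the vertex common to $c_{k-1}$ and $c_k$.

If $v_k$ is special, the $m$ chambers of $H^-$ containing $v_k$ form a gallery from $c_{k-1}^-$ to $c_k^-$. Let $b_k$ be its \emph{second} chamber, and let $H_k$ be the wall between $c_{k-1}^-$ and $b_k$. The Weyl cone $\cC$ with $b_k\subset v_k-\cC$ does not depend on $k$. Since $m\geq3$, neither boundary ray of $\cC$ is parallel to $H$.

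Let $n\geq1$. The set $\bigcap_{k=1}^n(v_k-\cC)$ is a cone $O-\cC$, whose tip $O$ is at distance at most a constant times $n$ from $v_1$. A \emph{base chamber} is a chamber $o$ that contains $O$ and has an interior point $\bar o$ in $O-\cC$. It lies in $H^-$.

Choose a base chamber $o$ and a chamber $x\in X$, and let $\phi$ be the random extension of $o\mapsto x$. Only finitely many chambers will matter, so the probability space can be regarded as finite. Put $y_k=\phi(c_k)$ and $y_k^-=\phi(c_k^-)$, and let $\E_k$ and $\E_k^-$ be the conditional expectations given $y_k$ and $y_k^-$. As $c_k^-$ is between $o$ and $c_k$, the chamber $y_k^-$ is a function of $y_k$. So
\[
\Delta_k=\E_k-\E_k^-
\]
is an orthogonal projection on $L^2$. It has norm at most $2$ on every $L^2(E)$.

\begin{lemma}\label{lem:chain}
We have $\E_l\Delta_k=\Delta_l\Delta_k$ for all $k,l$, and $\Delta_l\Delta_k\Delta_j=\Delta_l\Delta_j$ for $j\leq k\leq l$.
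\end{lemma}

\begin{proof}
The only wall separating $c_k$ from $c_k^-$ is $H$, and it separates $c_k$ from $c_l^-$. By Lemma~\ref{lem:markov}, the law of $y_k$ given $(y_k^-,y_l^-)$ is its law given $y_k^-$. So $\E_l^-\Delta_k=0$, which is the first claim. A wall separating $c_j$ from $c_k$ also separates $c_j$ from $c_l$, so the same lemma gives $\E_l\E_k\E_j=\E_l\E_j$. The second claim follows.
\end{proof}

\begin{definition}\label{def:admissible}
A Banach space $E$ has \emph{decay} if there are $C,\theta>0$ such that, for all $n$ and all the choices above,
\begin{equation}\label{eq:decay}
\norm{\Delta_n\Delta_0}_{B(L^2(E))}\leq Ce^{-\theta n}.
\end{equation}
It is \emph{admissible} for $X$ if $E$ or $E^*$ has decay.
\end{definition}

By duality, $E^*$ has decay if and only if $\Delta_0\Delta_n$ satisfies \eqref{eq:decay} on $L^2(E)$.

\subsection{Crossing a special vertex}

\begin{lemma}\label{lem:local}
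Let $1\leq k\leq n$ with $v_k$ special, let $t=q_{H_k}$, and let $F\in L^2(E)$ be in the range of $\Delta_{k-1}$. Conditionally on $\phi(b_k)$, there are $t$ pairwise independent centred vectors $F_a$ with
\[
\E_kF=\frac1t\sum_aF_a\quad\text{and}\quad\frac1t\sum_a\E\norm{F_a}^2=\E\norm{F}^2.
\]
\end{lemma}

\begin{proof}
No wall through $v_k$ separates $b_k$ from $o$. So $b_k$ is between $o$ and every chamber containing $v_k$, and $z=\phi(b_k)$ is a function of $y_k$ and also of $y_{k-1}^-$. Fix $z$. Apply Lemma~\ref{lem:markov} to the chamber opposite $b_k$ at $v_k$. It shows that the $2m$ chambers at $v_k$ are mapped to a uniformly random apartment through $z$ in the link of $\phi(v_k)$. This link is a bipartite graph of diameter $m$ and girth $2m$. Its edges are chambers, and its apartments are the $2m$-cycles.

Let $w$ be the endpoint of the edge $z$ that corresponds to the panel of $b_k$ on $H_k$. Then $y_{k-1}^-$ is one of the $t$ edges $a\neq z$ at $w$, and $y_{k-1}$ continues it away from $w$. Write $F=f(y_{k-1})$. By assumption, $f$ has mean zero on the continuations of each $a$.

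The edge $y_k$ is the last one of a path of length $m$ that leaves $w$ along $z$. Knowing $y_k$ amounts to knowing the endpoint $w'$ of this path, which is uniformly distributed among the vertices opposite $w$. Each edge $a\neq z$ at $w$ begins exactly one path of length $m$ from $w$ to $w'$. Let $u_a$ be the second edge of that path. These $t$ paths correspond to the apartments containing $z$ and $w'$, so $\E_kF=\frac1t\sum_af(u_a)$.

Let $a\neq a'$, and let $u$ and $u'$ continue $a$ and $a'$. The vertices $w'$ with $(u_a,u_{a'})=(u,u')$ correspond to the apartments of the link containing the gallery $u,a,a',u'$. This gallery is minimal because $m\geq3$. By Lemma~\ref{lem:count}, the number of these apartments does not depend on $(u,u')$. So the $u_a$ are pairwise independent, and $u_a$ is uniform among the continuations of $a$. Take $F_a=f(u_a)$.
\end{proof}

With the scalar case of Lemma~\ref{lem:convex} we obtain
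\begin{equation}\label{eq:hilbert}
\norm{\Delta_k\Delta_{k-1}}_{B(L^2)}\leq q_{H_k}^{-1/2}\quad\text{if $1\leq k\leq n$ and $v_k$ is special.}
\end{equation}

\subsection{Admissible spaces}

\begin{theorem}\label{thm:admissible}
There is $\tau>0$, depending only on $X$ and equal to $1$ in type $\tilde A_2$, such that $E$ has decay in each of the following cases:
\begin{enumerate}
\item $E$ is superreflexive;
\item $E$ has type $p$ and cotype $r$ with $\tau(\frac12-\frac1r)<1-\frac1p$.
\end{enumerate}
In particular, the spaces listed in the main theorem are admissible.
\end{theorem}

\begin{proof}
For the last assertion, note that (2) holds if $r=2$ and $p>1$, and hence for the dual of a space of type $2$. For $\tau=1$ it reads $\frac1p-\frac1r<\frac12$.

(1) We may assume that $E$ is uniformly convex. By Lemma~\ref{lem:chain}, $\Delta_n\Delta_0=\E_n\cdots\E_1\Delta_0$, and $\E_k$ maps the range of $\Delta_{k-1}$ into the range of $\Delta_k$. This restriction of $\E_k$ has norm at most $1$. If $v_k$ is special, it has norm at most $\rho<1$ by Lemmas~\ref{lem:local} and~\ref{lem:convex}. Special vertices occur periodically, so \eqref{eq:decay} holds.

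(2) Choose nonzero $\lambda,\lambda'\in\Lambda$ on the two boundary rays of $\cC$ such that $\nu=\lambda-\lambda'$ is parallel to $H$ and points in the chosen direction. Define $L$ by $c_k+\nu=c_{k+L}$. The walls $H_k$ form a full parallel class, since every wall parallel to them meets $H$ at angle $\pi/m$. Let $Q$ be the product of the parameters of these walls, taken modulo $\Z\nu$. Let $Q'$ be the same product for the walls parallel neither to $H$ nor to the $H_k$.

Multiplying $\lambda$ and $\lambda'$ by an integer raises $Q$ and $Q'$ to that power, so $\log Q'/\log Q$ does not depend on $\nu$. Let $\tau$ be its maximum over the choices of wall, side and direction, which are finite in number up to $W$. In type $\tilde A_2$ we have $Q=Q'$, so $\tau=1$. By the hypothesis we can fix $\lambda,\lambda'$ so long that
\begin{equation}\label{eq:half}
C_E^2\,Q^{\frac1p-1}\,Q'^{\,\frac12-\frac1r}\leq\tfrac12.
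\end{equation}

Put $e_j=c_{jL}-\lambda$, so that $e_{j+1}=c_{jL}-\lambda'$. These chambers lie in $H^-$. Let $\bar e_j$ be the barycentre of $e_j$. In the basis $(\lambda,\lambda')$, the cone $\cC$ is the positive quadrant and $\nu=(1,-1)$. Since $v_1-\bar o$ and $v_n-\bar o$ lie in $\cC$, the coordinates of $\bar e_j-\bar o$ are at least $j-j_0$ and $n/L-j-j_0$, for a constant $j_0\geq0$. So $\bar e_j-\bar o\in\cC$ when $j_0\leq j\leq n/L-j_0$. All indices below are taken in this range.

It follows that $e_j$ and $e_{j+1}$ are between $o$ and $c_{jL}$. As they lie in $H^-$, they are also between $o$ and $c_{jL}^-$. So $\zeta_j=\phi(e_j)$ and $\zeta_{j+1}$ are functions of $y_{jL}^-$. For a function $F$ of $y_{jL}$, consider the Gaussian norm
\[
N_j(F)=\norm{F}_{(\zeta_j,\zeta_{j+1})},
\]
where $\Omega$ is the set of values of $y_{jL}$. Given $\zeta_j$, there are boundedly many values of $y_{jL}$. So by Lemma~\ref{lem:gauss}(1), $N_j$ is equivalent to the norm of $L^2(E)$, uniformly in $j,n,o,x$.

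Next we count with Lemma~\ref{lem:count}. Write a wall as a level set of a linear form $\beta$ that is nonnegative on $\cC$. By the choice of $\cC$, we have $\beta(\nu)<0$ exactly for the walls $H_k$. A wall separating $e_j$ from both $o$ and $e_{j+1}$ has $\beta(\nu)<0$. A wall separating $e_{j+2}$ from both $o$ and $e_{j+1}$ has $\beta(\nu)>0$. The walls separating a chamber from its translate by $\nu$ are distinct modulo $\Z\nu$. Therefore, given $\zeta_{j+1}$, there are at most $Q$ values of $\zeta_j$ and at most $Q'$ values of $\zeta_{j+2}$.

The operator $T=\Delta_{(j+1)L}\Delta_{jL}$ commutes with multiplication by functions of $\zeta_{j+1}$. Its scalar norm is at most $Q^{-1/2}$, by Lemma~\ref{lem:chain} and \eqref{eq:hilbert}. So Lemma~\ref{lem:gauss} and \eqref{eq:half} give
\begin{align*}
N_{j+1}(TF)&\leq C_EQ'^{\,\frac12-\frac1r}\norm{TF}_{\zeta_{j+1}}
\leq C_EQ'^{\,\frac12-\frac1r}Q^{-\frac12}\norm{F}_{\zeta_{j+1}}\\
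&\leq C_E^2Q'^{\,\frac12-\frac1r}Q^{\frac1p-1}N_j(F)\leq\tfrac12N_j(F).
\end{align*}
By Lemma~\ref{lem:chain}, $\Delta_n\Delta_0$ is the product of $\Delta_n$, of consecutive operators $T$, and of $\Delta_0$. The number of factors $T$ is $n/L$ up to a bounded error, which proves \eqref{eq:decay}.
\end{proof}

\subsection{Comparison with biaffine planes}
The next statement only serves to relate our results to \cite{LSW}. We use the notation of \cite[\S5]{LSW}, where admissibility means that the operators $T_n-T_{n+1}$ decay exponentially on $L^2(E)$, uniformly in the base vertex, for $X$ and for its dual.

\begin{proposition}\label{prop:A2}
In type $\tilde A_2$, Definition~\ref{def:admissible} agrees with admissibility in the sense of \cite{LSW}.
\end{proposition}

\begin{proof}
Here $O$ is a vertex, and the vertices of $c_0,\dots,c_n$ off $H$ form the side opposite $O$ of a regular triangle of size $n$. The chamber $x$ is an incident pair $a$ in the link of $\phi(O)$. Taking the vertex off the wall identifies the values of $y_0$ and $y_n$ with $\mathcal L_n^a$ and $\mathcal P_n^a$, up to exchanging points and lines.

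Given $y_n=p$, there are $q^n$ values of $y_0$ by Lemma~\ref{lem:count}. They are the lines incident with $p$ at level $n$. They have distinct $y_0^-$, since $c_0$ is between $c_0^-$ and $c_n$. So $\E_n\E_0^-$ averages over $q^{n+1}$ lines incident with $p$ at level $n-1$, that is, over all of them. Thus $\Delta_n\Delta_0$ is $M_n^a-M_{n-1}^a$. Reversing the direction along $H$ preserves $\cC$ and $o$ and exchanges points and lines, so $E$ has decay if and only if $E^*$ does.

Decay of $M_n^a-M_{n-1}^a$ implies decay of $T_n-T_{n+1}$ by \cite[Proposition~5.8]{LSW}. Conversely, for $n\geq1$ the compression of $T_n$ to $\mathcal L^a$ and $\mathcal P^a$ is a fixed multiple of $qM_n^a-M_{n+1}^a$. Compose the compression of $T_n-T_{n+1}$ with $E_{n+2}-E_{n+1}$. By \cite[Lemma~5.1]{LSW}, the result is the same multiple of $M_{n+2}^a-M_{n+1}^a$.
\end{proof}

\section{Averaging over the base chamber}\label{sec:averaging}

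In this section and the next, $E$ is admissible with exponent $\theta$, and $\pi$ satisfies \eqref{eq:growth}. Constants $K$ depend only on $X$, $\omega_1$ and $\omega_2$. We assume that $K\alpha\leq\theta/4$ for the finitely many $K$ that occur; this defines $\alpha_0$.

\begin{proposition}\label{prop:wall}
Let $c$ and $d$ be chambers on the same side of a wall $H$, each with an edge on $H$, and let these edges be $n\geq1$ steps apart. Then
\[
\norm{A(c,d)-A(c,\sigma_Hd)}_{3\to5}\leq Ce^{-\theta n/2}.
\]
\end{proposition}

\begin{proof}
Assume that $E$ has decay, and number the chambers so that $d=c_0$ and $c=c_n$. (If $E^*$ has decay, take $c=c_0$ and $d=c_n$, and exchange the indices $0$ and $n$ below.) Choose a base chamber $o$, and let $s=\delta(c_0,c_0^-)$.

Let $f\in\iE_3$. For $x,y\in X$ with $\delta(x,y)=\delta(o,c_n)$, put
\[
G(x,y)=\E\big[f(\phi(c_0))-A_sf(\phi(c_0^-))\bigm|\phi(o)=x,\ \phi(c_n)=y\big].
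\]
Then $G(\gamma x,\gamma y)=\pi(\gamma)G(x,y)$. For fixed $x$, Lemma~\ref{lem:chain} shows that $G(x,y_n)=\Delta_n\Delta_0\big(f(y_0)\big)$. For fixed $y$, the average of $G(x,y)$ over $x$ is the value at $y$ of
\begin{align*}
g&=A(c_n,c_0)f-A(c_n,c_0^-)A_sf=A(c_n,c_0)(1-A_s^2)f\\
&=(1-q_s^{-1})\big(A(c_n,c_0)-A(c_n,c_0^-)\big)f.
\end{align*}
Here we used $A(c_n,c_0^-)=A(c_n,c_0)A_s$ and $1-A_s^2=(1-q_s^{-1})(1-A_s)$.

The space $(E,\norm{\cdot}_{x,4})$ embeds isometrically in a finite $\ell^2$-sum of copies of $E$. So it satisfies \eqref{eq:decay} with the same constants. In the following, expectations refer to the random extension of $o\mapsto x$. We use in turn Jensen's inequality with \eqref{eq:transport}, then \eqref{eq:compare}, \eqref{eq:decay}, and \eqref{eq:compare} again:
\begin{align*}
\norm{g}_5^2&\leq\int\E\norm{G(x,y_n)}_{y_n,5}^2\,d\vol(x)
\leq Ce^{2K\alpha n}\int\E\norm{G(x,y_n)}_{x,4}^2\,d\vol(x)\\
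&\leq Ce^{(2K\alpha-2\theta)n}\int\E\norm{f(y_0)}_{x,4}^2\,d\vol(x)\\
&\leq Ce^{(4K\alpha-2\theta)n}\int\E\norm{f(y_0)}_{y_0,3}^2\,d\vol(x).
\end{align*}
The last integral is $\norm{f}_3^2$ by \eqref{eq:transport}.
\end{proof}

\section{Convergence to projection on constant functions}\label{sec:convergence}

Let $\omega\in\Lambda$ be nonzero and parallel to a wall. Let $W_\omega$ be the infinite dihedral group generated by the reflections in the walls parallel to $\omega$. It commutes with $\omega$, and it acts simply transitively on the strips into which these walls cut $\Sigma$. In this section $C$ may depend on the chambers in the statements, but not on $n$.

\begin{lemma}\label{lem:sideways}
For all chambers $c,d$ and all $w\in W_\omega$,
\[
\norm{A(c,d+n\omega)-A(wc,d+n\omega)}_{2\to6}\leq Ce^{-\theta n/2}.
\]
\end{lemma}

\begin{proof}
Moving one strip at a time, we may assume that $w=\sigma_H$, where $H$ bounds the strip containing $c$. The operator to be estimated is then
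\[
D_n=A(c,d+n\omega)-A(c,\sigma_Hd+n\omega).
\]
Exchanging $d$ and $\sigma_Hd$, we may assume that $d$ is on the same side of $H$ as $c$. Let $e$ be a chamber in the strip of $c$ with an edge on $H$.

No wall separating $c$ from $e$ is parallel to $\omega$. So for large $n$, the chambers $d+n\omega$ and $\sigma_Hd+n\omega$ lie on one fixed side of each of these walls. Lemma~\ref{lem:move} and $W$-invariance give an operator $U$, independent of large $n$, with
\[
D_n=U\big(A(e-n\omega,d)-A(\sigma_He-n\omega,d)\big).
\]
The walls separating $e$ from $d$ differ from $H$. So the adjacent chambers $e-n\omega$ and $\sigma_He-n\omega$ lie on the same side of each of them, and this side is independent of large $n$. Lemma~\ref{lem:move} now gives a fixed $V$ with
\[
D_n=U\big(A(e-n\omega,e)-A(e-n\omega,\sigma_He)\big)V.
\]
By \eqref{eq:trivial}, $V\colon\iE_2\to\iE_3$ and $U\colon\iE_5\to\iE_6$ are bounded. The edges of $e$ and $e-n\omega$ on $H$ are at least $n$ steps apart, so Proposition~\ref{prop:wall} applies.
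\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:convergence}]
We claim that for any two chambers $c,c'$,
\begin{equation}\label{eq:forget}
\norm{A(c,d_0+n\kappa)-A(c',d_0+n\kappa)}_{1\to6}\leq Ce^{-\theta n/4}.
\end{equation}
The stabilizer in $W$ of a special vertex is generated by the reflections in its two walls parallel to $\omega_1$ and $\omega_2$. Every wall contains a special vertex, so $W_{\omega_1}$ and $W_{\omega_2}$ generate $W$. By the triangle inequality and symmetry, it suffices to treat $c'\in W_{\omega_1}c$.

Fix $j$ so large that $\bar d_0+j\kappa-\bar c$ and $\bar d_0+j\kappa-\bar c'$ lie in the cone spanned by $\omega_1$ and $\omega_2$, where bars denote barycentres. For $n\geq j$, the chamber $e_n=d_0+j\omega_2+n\omega_1$ is between $d_0+n\kappa$ and each of $c,c'$. By \eqref{eq:product}, the difference in \eqref{eq:forget} is
\[
\big(A(c,e_n)-A(c',e_n)\big)\,A(e_n,d_0+n\kappa).
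\]
The right factor has norm at most $Ce^{K\alpha n}$ from $\iE_1$ to $\iE_2$, by \eqref{eq:trivial}. Lemma~\ref{lem:sideways} bounds the left factor, and \eqref{eq:forget} follows.

Taking $c=d_0$ and $c'=d_0-\kappa$ gives $\norm{P_n-P_{n+1}}_{1\to6}\leq Ce^{-\theta n/4}$. So $P_n$ converges exponentially fast to some $P$. Now take $c=d_0$ and let $c'$ be $s$-adjacent to $d_0$. By Lemma~\ref{lem:move}, $A(c',d_0+n\kappa)=A_s^{\pm1}P_n$, with a sign independent of large $n$. Passing to pointwise limits, we get $A_sPf=Pf$ for all $f\in\iE_1$ and $s\in S$. So $Pf$ is constant on the chambers containing any given panel, and hence on $X$.
\end{proof}

\section{Lattices are undistorted}\label{sec:undistorted}

\subsection{Spectral gap}
We apply Section~\ref{sec:convergence} to the trivial representation on $\C$, with $\alpha=0$. This does not require $\Gamma$ to be finitely generated. Every $\iE_i$ is then $L^2(\Gamma\backslash X)$. The operators $A(c,d)$ are contractions, and they preserve the subspace $L^2_0$ of functions of integral zero.

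\begin{proposition}\label{prop:gap}
There are $C,\varepsilon>0$ such that $\norm{A(c,d)}_{B(L^2_0)}\leq Ce^{-\varepsilon\ell(c,d)}$ for all chambers $c,d$.
\end{proposition}

\begin{proof}
All norms are taken on $L^2_0$. Theorem~\ref{thm:convergence} gives $\norm{P_j}\to0$. Given $j$, choose a translation $\eta\in W_{\omega_1}$ whose second coordinate in the basis $(\omega_1,\omega_2)$ is at least $j$. For large $n$, \eqref{eq:product} shows that $A(d_0-\eta,d_0+n\omega_1)=A(d_0,d_0+n\omega_1+\eta)$ is $P_j$ times a contraction. By Lemma~\ref{lem:sideways}, $\limsup_n\norm{A(d_0,d_0+n\omega_1)}\leq\norm{P_j}$. So the operators $A(d_0,d_0+n\omega_1)=A(d_0,d_0+\omega_1)^n$ tend to $0$, and therefore do so exponentially fast.

The same holds for $\omega_2$, and for each of the $2m$ Weyl cones. Up to $W$, every pair of chambers is $(d_0,d)$ with $d$ at bounded distance from some $d_0+n_1\omega_1+n_2\omega_2$, for one of these cones and $n_1,n_2\geq0$. We conclude with \eqref{eq:product} and Lemma~\ref{lem:move}.
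\end{proof}

The first step of the next proof, the decay of the volume of the cusps, follows \cite{Sal} and \cite[\S9]{LSW}.

\begin{lemma}\label{lem:height}
There are $C_0,K_0$ such that $A(c,d)(h^2)(x)\leq C_0$ whenever $\ell(c,d)\geq K_0h(x)$.
\end{lemma}

\begin{proof}
For $u\in L^2(\Gamma\backslash X)$, Proposition~\ref{prop:gap} gives
\begin{equation}\label{eq:pointwise}
\Big|A(c,d)u(x)-\int u\,d\vol\Big|\leq Ce^{-\varepsilon\ell(c,d)}\vol(x)^{-1/2}\norm{u}_{L^2}.
\end{equation}
Take for $u$ the indicator of $\{h>R\}$, with $x=x_0$ and $\ell(c,d)=R$. Then $A(c,d)u(x_0)=0$, so $\vol\{h>R\}\leq Ce^{-\varepsilon R}$. In particular $h^2\in L^2$.

Let $q=\max_sq_s$. The orders of the stabilizers of two adjacent chambers differ by a factor of at most $q$, so $\vol(x)\geq q^{-h(x)}\vol(x_0)$. Now apply \eqref{eq:pointwise} to $u=h^2$, with $K_0=(\log q)/(2\varepsilon)$.
\end{proof}

\subsection{A detour in a random apartment}
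A minimal gallery from $x_0$ to $\gamma x_0$ may go far from the orbit of $x_0$. We go around it instead.

\begin{proposition}\label{prop:detour}
There is $C_1\geq1$ such that every $\gamma\in\Gamma$ with $|\gamma|_X\geq1$ is a product $g_1\cdots g_N$ with
\[
\sum_{i=1}^N(1+|g_i|_X)^2\leq C_1|\gamma|_X.
\]
\end{proposition}

\begin{proof}
No constant below depends on $\gamma$. Let $R=|\gamma|_X$. Choose chambers $c,d$ of $\Sigma$ with $\delta(c,d)=\delta(x_0,\gamma x_0)$, and let $\bar c,\bar d$ be their barycentres. Let $\phi$ be the random extension of $c\mapsto x_0$, $d\mapsto\gamma x_0$.

Let $\cC_0,\cC_1,\dots,\cC_m=-\cC_0$ be consecutive Weyl cones with $\bar c-\bar d\in\cC_0$, and let $u_i$ be the unit vector in $\cC_{i-1}\cap\cC_i$. Choose points $z_i\in(\bar c+\cC_i)\cap(\bar d+\cC_i)$ within distance $K_1R$ of $\bar c$, with $z_0=\bar c$ and $z_m=\bar d$. Let $M=K_2R$, where $K_2$ is a large constant. Consider the polygonal path with vertices
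\[
z_0,\ z_0+Mu_1,\ z_1+Mu_1,\ z_1+Mu_2,\ \dots,\ z_{m-1}+Mu_m,\ z_m+Mu_m,\ z_m.
\]
Each of its points can be written $z=z'+\lambda$ in such a way that:
\begin{enumerate}
\item $\lambda$ shares a Weyl cone with $z'-\bar c$, and also shares one with $z'-\bar d$;
\item either $z'\in\{\bar c,\bar d\}$, or $|z'-\bar c|\leq K_1R$ and $|\lambda|\geq M/2$.
\end{enumerate}
Indeed, on the first and last segments take $z'=\bar c$ and $z'=\bar d$. On $z_i+M[u_i,u_{i+1}]$ take $z'=z_i$. On $[z_{i-1},z_i]+Mu_i$ take $\lambda=Mu_i$, and use that $\cC_{i-1}\cup\cC_i$ is convex.

Mark $N+1\leq CR$ points along the path, including its ends, with consecutive distances at most $1$. Translating all points by a small generic vector, we may assume that no marked point $z$ and no associated $z'$ lies on a wall. Let $e$ and $e'$ be the chambers containing $z$ and $z'$. By (1), $e'$ is between $e$ and each of $c,d$. Lemma~\ref{lem:markov} gives
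\[
\E\big[h(\phi(e))^2\bigm|\phi(e')\big]=A(e',e)(h^2)(\phi(e')).
\]
In the first case of (2), $h(\phi(e'))=0$. In the second, $h(\phi(e'))\leq\ell(c,e')$, and $\ell(e',e)\geq K_0\ell(c,e')$ if $K_2$ is large enough. In both cases Lemma~\ref{lem:height} gives $\E\,h(\phi(e))^2\leq C_0$.

So for some $\phi$, the images $x_0,x_1,\dots,x_N=\gamma x_0$ of the marked chambers satisfy $\sum_ih(x_i)^2\leq CR$ and $\ell(x_{i-1},x_i)\leq C$. Choose $\gamma_i\in\Gamma(x_i)$ with $\gamma_0=1$ and $\gamma_N=\gamma$, and put $g_i=\gamma_{i-1}^{-1}\gamma_i$. Then $|g_i|_X\leq h(x_{i-1})+h(x_i)+C$, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:undistorted}]
The set $\{g\mid|g|_X\leq C_1\}$ is finite. Let $|\cdot|$ be the associated word length, a priori with values in $[0,\infty]$. We show by induction on $R=|\gamma|_X$ that $|\gamma|\leq(1+R)^2$. This is clear if $R\leq C_1$. Otherwise, the factors in Proposition~\ref{prop:detour} satisfy $|g_i|_X<\sqrt{C_1R}<R$. The induction hypothesis then gives
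\[
|\gamma|\leq\sum_i(1+|g_i|_X)^2\leq C_1R\leq R^2.
\]
This completes the induction, so $\Gamma$ is finitely generated. The same display shows that $|\gamma|\leq1+C_1|\gamma|_X$ for all $\gamma$. Finally $|\gamma|_X\leq C_1|\gamma|$ by the triangle inequality.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} P.~Abramenko and K.~S.~Brown, \emph{Buildings: theory and applications}, Graduate Texts in Mathematics 248, Springer, 2008.

\bibitem{BFGM} U.~Bader, A.~Furman, T.~Gelander and N.~Monod, \emph{Property (T) and rigidity for actions on Banach spaces}, Acta Math. 198 (2007).

\bibitem{BFL} U.~Bader, A.~Furman and J.~Lécureux, \emph{Normal subgroup theorem for groups acting on $\tilde A_2$-buildings}, arXiv:2310.13472.

\bibitem{HNVW} T.~Hytönen, J.~van Neerven, M.~Veraar and L.~Weis, \emph{Analysis in Banach spaces, Volume II}, Springer, 2017.

\bibitem{LS} T.~de Laat and M.~de la Salle, \emph{Actions of higher rank groups on uniformly convex Banach spaces}, arXiv:2303.01405.

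\bibitem{Laf08} V.~Lafforgue, \emph{Un renforcement de la propriété (T)}, Duke Math. J. 143 (2008).

\bibitem{Laf09} V.~Lafforgue, \emph{Propriété (T) renforcée banachique et transformation de Fourier rapide}, J. Topol. Anal. 1 (2009).

\bibitem{LSW} J.~Lécureux, M.~de la Salle and S.~Witzel, \emph{Strong property (T), weak amenability and $\ell^p$-cohomology in $\tilde A_2$-buildings}, arXiv:2010.07043.

\bibitem{LW} J.~Lécureux and S.~Witzel, \emph{The normal subgroup theorem for lattices on two-dimensional Euclidean buildings}, arXiv:2605.06163.

\bibitem{LY} E.~Leuzinger and R.~Young, \emph{Filling functions of arithmetic groups}, arXiv:1710.00732.

\bibitem{Liao} B.~Liao, \emph{Strong Banach property (T) for simple algebraic groups of higher rank}, arXiv:1301.1861.

\bibitem{LMR} A.~Lubotzky, S.~Mozes and M.~S.~Raghunathan, \emph{The word and Riemannian metrics on lattices of semisimple groups}, Publ. Math. IHÉS 91 (2000).

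\bibitem{Opp22} I.~Oppenheim, \emph{Banach property (T) for $\mathrm{SL}_n(\Z)$ and its applications}, arXiv:2207.04407.

\bibitem{Opp24} I.~Oppenheim, \emph{Property (T) for groups acting on affine buildings}, arXiv:2410.05716.

\bibitem{Par} J.~Parkinson, \emph{Buildings and Hecke algebras}, J. Algebra 297 (2006).

\bibitem{Pis} G.~Pisier, \emph{Martingales in Banach spaces}, Cambridge University Press, 2016.

\bibitem{Sal} M.~de la Salle, \emph{Strong property (T) for higher rank lattices}, Acta Math. 223 (2019), arXiv:1711.01900.

\bibitem{TW} T.~Titz Mite and S.~Witzel, \emph{Non-residually finite $\tilde C_2$-lattices}, arXiv:2509.05054.

\bibitem{Yao} J.~Yao, \emph{Strong Banach property (T) for $\mathrm{SL}_3(\mathbb R)$}, arXiv:2611.30842.

\end{thebibliography}

\end{document}
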